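\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\Pb}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\vr}{\varrho}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\hh}{\mathfrak h}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fB}{\mathfrak B}
\newcommand{\Lc}{\mathcal L}
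\newcommand{\Tc}{\mathcal T}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Ac}{\mathcal A}
\newcommand{\di}{\,\mathrm d}

\title{How does a misanthrope process fluctuate?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove strong KPZ universality for all attractive nearest neighbor misanthrope processes with bounded occupation numbers, and for all nearest neighbor zero-range processes with bounded non-decreasing rates. At every density where the flux has non-zero second derivative, the height functions converge jointly to KPZ fixed points driven by one directed landscape. From a step initial condition we obtain the Airy$_2$ process, hence the GUE Tracy--Widom law, inside the rarefaction fan, even when the flux is neither concave nor convex. The second class particle, initialized as by M.\ Bal\'azs and A.\ L.\ Nagy, has a universal limit law on the scale $t^{2/3}$ in and near equilibrium. The rates are fixed, and we assume neither integrability nor microscopic concavity. The proof adds a reversible dynamics of strength $\nu$ to the process. Monotonicity in $\nu$ bounds the height from one side by the KPZ equation, and an inequality for a Karlin--McGregor crossing weight shows that this bound is sharp. Analytic continuation in $\nu$ then returns us to the original model.
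\end{abstract}

\section{Introduction}

A one-dimensional driven particle system with one conserved quantity is expected to belong to the Kardar--Parisi--Zhang (KPZ) class wherever its hydrodynamic flux is curved. The current across a characteristic line should fluctuate on the scale $t^{1/3}$, and a second class particle should wander off that line on the scale $t^{2/3}$. The limit laws should depend on the rates only through two scale factors. The misanthrope processes are a natural family in which to test this prediction. They are attractive and have product stationary distributions, so the scale factors are explicit, but for a general member no exact solution is known.

Our starting point is the paper \cite{BN} of M.\ Bal\'azs and A.\ L.\ Nagy. Extending an argument of P.\ A.\ Ferrari and C.\ Kipnis \cite{FK}, they found an initial distribution under which the law of the second class particle is an exact function of the mean density profile of a step. Hydrodynamics then gave them its limit on the scale $t$. They recall that the superdiffusive behavior known for exclusion is conjectured to hold much more widely. We prove this, with the limit distributions, for misanthrope processes with bounded occupation numbers and for zero-range processes with bounded rates. We obtain
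\begin{enumerate}
\item[(i)] convergence to the KPZ fixed point from general initial data, and to the directed landscape under the basic coupling;
\item[(ii)] Airy$_2$ fluctuations in the rarefaction fan; and
\item[(iii)] the limit law of the second class particle on the scale $t^{2/3}$, in equilibrium and for steps of size $t^{-1/3}$.
\end{enumerate}

Step initial conditions are also our main tool. With a geometric vertical shift, a step has a monotone density with respect to an eigenmeasure of the dynamics, and this density stays monotone in time. We add to the generator $\nu$ times a heat-bath dynamics and call $\nu$ the viscosity. Monotonicity of the density has two consequences. First, the height is stochastically monotone in $\nu$. Viscosity of order $t^{1/3}$ is the weakly asymmetric regime, so the height is bounded from one side by the KPZ equation and hence by the KPZ fixed point. Second, the weight with which an independent random walk crosses the height function satisfies an exact inequality in the other direction, and the KPZ fixed point turns this inequality into an equality. Together the two bounds identify the limit. The crossing inequality holds at $\nu=0$ for zero-range processes, and for $\nu$ above a constant in the other models. In the latter case two-time correlations are bounded analytic functions of $\nu$, and Vitali's theorem carries the limit to $\nu=0$.

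\bigskip
\noindent\emph{Earlier results.}
For the totally asymmetric simple exclusion process (TASEP), the Tracy--Widom limit is due to K.\ Johansson \cite{J}. The stationary limit laws were found by J.\ Baik and E.\ Rains \cite{BR} and by M.\ Pr\"ahofer and H.\ Spohn \cite{PS}, and were proved for the TASEP by P.\ L.\ Ferrari and H.\ Spohn \cite{FS}. Results for other solvable systems include \cite{TW,A,FV}. The KPZ fixed point was constructed by K.\ Matetski, J.\ Quastel and D.\ Remenik \cite{MQR}, and the directed landscape by D.\ Dauvergne, J.\ Ortmann and B.\ Vir\'ag \cite{DOV}. Convergence to these objects is known for the KPZ equation \cite{QS,V,W}, for the ASEP and the stochastic six-vertex model \cite{ACH1,ACH2}, and for certain non-integrable perturbations of the TASEP \cite{QS,DZ}. The comparison method of J.\ Quastel and S.\ Sarkar \cite{QS} is the closest predecessor of this work. It needs a solvable model with the same stationary distribution, which is not available here. For the misanthrope family, M.\ Bal\'azs, J.\ Komj\'athy and T.\ Sepp\"al\"ainen \cite{BKS} proved the exponents $1/3$ and $2/3$ under a microscopic concavity hypothesis, which has been checked in special cases.

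Several ingredients are borrowed. Our weakly asymmetric limit follows P.\ Gon\c calves, M.\ Jara and S.\ Sethuraman \cite{GJ,GJS} and uses the uniqueness theorem of M.\ Gubinelli and N.\ Perkowski \cite{GP}. Identity \eqref{eq:ejs} is a form of the Rains--Emrah--Janjigian--Sepp\"al\"ainen formula \cite{R,EJS,LS}. The crossing weight is built from the determinant of S.\ Karlin and J.\ McGregor \cite{KM} and is a relative of the hitting operators of \cite{MQR}. The telescoping we use for it resembles the matrix product ansatz \cite{DEHP}. Monotonicity was used to enlarge the class of initial data in \cite{ACH2}. The passage from the fixed point to the landscape is a theorem of D.\ Dauvergne and L.\ Zhang \cite{DZ}.

\bigskip
\noindent\emph{Organization of the paper.}
Section \ref{s:models} defines the models and Section \ref{s:main} states the limit theorems. Section \ref{s:add} contains the finite-time results behind them. Section \ref{s:known} lists what we use about the limit objects, and Section \ref{s:ex} gives examples. All proofs are in Section \ref{s:proofs}.

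\section{Models}\label{s:models}

\subsection{State space and initial distributions}
Let $1\le K\le\infty$ and $I=\{x\in\Z:0\le x\le K\}$. A \emph{height function} is a sequence $h\in\Z^\Z$ whose increments $\om_i=h_i-h_{i-1}$, the occupation numbers, belong to $I$. (This sign is opposite to the one in \cite{BN}.) Height functions are ordered coordinate-wise. The words increasing and decreasing are meant in the weak sense.

Fix an increasing function $f:I\setminus\{0\}\to(0,\infty)$. Put $\mu(x)=1/(f(1)\cdots f(x))$ on $I$ and $\mu=0$ elsewhere, so that $\mu$ is log-concave. The distribution
\[
\Gamma^\theta(x)=e^{\theta x}\mu(x)/Z(\theta)
\]
has a strictly increasing mean $\vr(\theta)$, with inverse $\theta(\cdot)$. All densities in this paper lie in $(0,K)$. Under the \emph{step distribution} $\sigma^{\vr,\la}$ we have $h_0=0$, and the $\om_i$ are independent with law $\Gamma^{\theta(\vr)}$ for $i\le0$ and $\Gamma^{\theta(\la)}$ for $i\ge1$.

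\subsection{Dynamics of the models}
A particle jumps from $i$ to $i+1$ at rate $p(\om_i,\om_{i+1})$, which lowers $h_i$ by one. It jumps from $i+1$ to $i$ at rate $q(\om_i,\om_{i+1})$, which raises $h_i$ by one. We write $L_i$ for the generator of these two moves and $L=\sum_iL_i$.

\begin{assumption}\label{as}
Each of $p,q$ is either identically zero or positive exactly on the jumps that keep the state space, and they are not both zero. The rate $p$ increases in its first variable and decreases in its second, and
\begin{equation}\label{eq:rev}
\mu(x)\mu(y)\,p(x,y)=\mu(x-1)\mu(y+1)\,p(y+1,x-1)\qquad(x\ge1,\ y<K).
\end{equation}
The function $(x,y)\mapsto q(y,x)$ has the same properties. For some function $g$,
\begin{equation}\label{eq:cyc}
(p+q)(x,y)-(p+q)(y,x)=g(x)-g(y).
\end{equation}
Finally, one of the following holds:
\begin{itemize}
\item[(A)] $K<\infty$; or
\item[(B)] $K=\infty$, $f$ is bounded, and $p(x,y)=\bar pf(x)$, $q(x,y)=\bar qf(y)$ with $f(0)=0$.
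\end{itemize}
\end{assumption}

This assumption is in force throughout. Conditions \eqref{eq:rev} and \eqref{eq:cyc} define the misanthrope family of \cite{C} and \cite[Section 5]{BN}. They make $\om$ stationary under each $\sigma^{\vr,\vr}$. With $j_i=(p-q)(\om_i,\om_{i+1})$, the \emph{hydrodynamic flux} is the real analytic function $G(\vr)=\E_{\sigma^{\vr,\vr}}j_0$. Reflecting space gives the \emph{mirror process}, with rates $p^*(x,y)=q(y,x)$ and $q^*(x,y)=p(y,x)$. It also satisfies Assumption \ref{as}, and its flux is $-G$.

We construct the process from two Poisson clocks per site, one for each move, with uniform marks that decide whether the move is made. Using the same clocks and marks for all initial data is the \emph{basic coupling}.

\subsection{Second class particles}
Two coupled systems that differ by one particle keep this property, and $Q(t)$ denotes the position of the discrepancy. Following \cite{BN}, let $\hat\Pb^{\vr,\la}$ be the law under which $Q(0)=0$ and the smaller configuration has independent coordinates. Their laws are $\Gamma^{\theta(\vr)}$ for $i<0$, $\Gamma^{\theta(\la)}$ for $i>0$, and
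\[
y\mapsto\frac{\Gamma^{\theta(\la)}([0,y])-\Gamma^{\theta(\vr)}([0,y])}{\vr-\la}
\]
at the origin. For $\vr=\la$ the quotient is replaced by its limit. By \cite[Theorem 4]{BN} (reflected when $\vr<\la$) and \cite[Theorem 2.2]{BS},
\begin{equation}\label{eq:scp}
\hat\Pb^{\vr,\la}\{Q(t)\le n\}=\frac{\vr-\E_{\sigma^{\vr,\la}}\om_{n+1}(t)}{\vr-\la},\qquad
\hat\Pb^{\vr,\vr}\{Q(t)=n\}=\frac{\mathbf{Cov}_{\sigma^{\vr,\vr}}(\om_n(t),\om_0(0))}{\mathbf{Var}_{\sigma^{\vr,\vr}}\,\om_0}.
\end{equation}

\section{Main results}\label{s:main}

Fix a density $u$ with $G''(u)<0$. The case $G''(u)>0$ follows by passing to the mirror process. Let $\chi$ be the variance of $\Gamma^{\theta(u)}$, and set
\[
v=G'(u),\qquad w=\bigl(\tfrac12\chi^2|G''(u)|N\bigr)^{1/3},\qquad \ell=2w^2/\chi .
\]
Interpolating $h$ linearly, we define the rescaled height
\begin{equation}\label{eq:scale}
\hh^N_t(x)=\frac{h_y(Nt)-uy+NtG(u)}{w},\qquad y=\lfloor vNt\rfloor+\ell x .
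\end{equation}
The space $C(\R)$ carries the topology of locally uniform convergence, $\Rightarrow$ denotes convergence in law, and $\|\fg\|=\sup_x|\fg(x)|/(1+|x|)$. A sequence $\fg^N$ of rescaled initial data, independent of the clocks, is \emph{admissible with limit} $\fg$ if $\fg^N\Rightarrow\fg$ in $C(\R)$ and $\|\fg^N\|$ is tight. With a directed landscape $\Lc$ independent of the initial data, put
\[
\Tc_{s,t}\fg(x)=\sup_y\{\fg(y)+\Lc(y,s;x,t)\},\qquad \Tc_t=\Tc_{0,t}.
\]
Then $\Tc_t\fg$ is the KPZ fixed point started from $\fg$. The letter $B$ denotes a standard two-sided Brownian motion.

\begin{theorem}[Convergence to the KPZ fixed point and the directed landscape]\label{t:main}
If $\hh_0^N$ is admissible with limit $\fg$, then for every $t>0$
\begin{equation}\label{eq:conv}
(\hh_0^N,\hh_t^N)\Rightarrow(\fg,\Tc_t\fg)\qquad\text{in }C(\R)^2 .
\end{equation}
More generally, run finitely many processes in the basic coupling, the $k$th from time $Ns_k$. Suppose that their rescaled initial data are admissible and converge jointly to $(\fg_k)_k$. Then for any $t_k>s_k$ we have $(\hh^{N,k}_{t_k})_k\Rightarrow(\Tc_{s_k,t_k}\fg_k)_k$, with the same $\Lc$ for all $k$.
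\end{theorem}

In equilibrium $\fg=\sqrt2B$, so the current across the characteristic has the Baik--Rains limit. Flat data give the Airy$_1$ process. A macroscopic step is not admissible, and it is treated in the next theorem.

\begin{theorem}[Fluctuations in the rarefaction fan]\label{t:fan}
Let $0<\la<u<\vr<K$ be fixed, and suppose that
\begin{equation}\label{eq:tangent}
G(z)<G(u)+v(z-u)\qquad\text{for all }z\in[\la,\vr]\setminus\{u\}.
\end{equation}
Start the process from $\sigma^{\vr,\la}$. Then $\hh^N_t\Rightarrow\Lc(0,0;\cdot,t)$ in $C(\R)$ for every $t>0$. In particular $\hh^N_1(x)+x^2$ converges to the Airy$_2$ process, and $\hh_1^N(0)$ to the GUE Tracy--Widom distribution.
\end{theorem}

Condition \eqref{eq:tangent} says that the ray $x=vt$ lies inside a rarefaction fan of the entropy solution, which takes the value $u$ on it. It holds automatically when $G$ is strictly concave.

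\begin{theorem}[Limit law of the second class particle]\label{t:scp}
Let $\alpha,\beta\in\R$, $\vr=u+\alpha w/\ell$ and $\la=u+\beta w/\ell$. Consider $(Q(N)-vN)/\ell$ under $\hat\Pb^{\vr,\la}$.
\begin{itemize}
\item If $\alpha=\beta=0$, it converges in law to the a.s.\ unique maximizer of $\sqrt2B(y)+\Lc(y,0;0,1)$.
\item If $\alpha\ne\beta$, it converges in law, and the limit has distribution function $(\alpha-M'(x))/(\alpha-\beta)$ at its continuity points. Here $M(x)=\E[\Tc_1\fg(x)-\Tc_1\fg(0)]$ and $\fg(x)=\sqrt2B(x)+\alpha\min(x,0)+\beta\max(x,0)$.
\end{itemize}
\end{theorem}

The first limit is the law whose density is the scaling function of \cite{PS}. Our theorems do not cover unbounded rates, models with $K=\infty$ other than zero-range processes, or steps with the extreme densities $0$ and $K$.

\section{Additional results}\label{s:add}

\subsection{Step distributions and viscosity}
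Let $S_i$ be the generator that, at rate one, resamples $h_i$ from the law proportional to $\mu(x-h_{i-1})\mu(h_{i+1}-x)$. For $\nu\ge0$ set
\[
L^\nu_i=L_i+\nu S_i,\qquad S=\sum_iS_i,\qquad L^\nu=L+\nu S .
\]
By symmetry, $Sh_i=\frac12\Delta h_i$, where $\Delta$ is the discrete Laplacian. Given two densities, define
\[
\delta=\theta(\vr)-\theta(\la),\qquad
\kappa=-\int_{\theta(\la)}^{\theta(\vr)}G(\vr(\theta))\di\theta,\qquad
m=m^{\vr,\la}=\sum_{y\in\Z}e^{-\delta y}\,\sigma^{\vr,\la}(\,\cdot-y).
\]
Thus $m$ is an infinite measure on height functions, made of vertical shifts of the step.

\begin{proposition}[Time reversal]\label{p:rev}
Let $\E_h$ refer to $L^\nu$ and $\E^*_h$ to its mirror process. For measurable $\Psi\ge0$,
\[
\int\E_h\Psi(h(0),h(t))\,m(\mathrm dh)=e^{\kappa t}\int\E^*_h\Psi(h(t),h(0))\,m(\mathrm dh).
\]
In particular, if the law of $h(0)$ has an increasing (decreasing) density with respect to $m$, then so does the law of $h(t)$.
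\end{proposition}

For $\delta>0$ the normalization of $\one\{h_0\ge0\}\,m$ is $\sigma^{\vr,\la}$ shifted by an independent geometric variable. For $\delta<0$ we use $\one\{h_0\le0\}\,m$ instead. We call these laws \emph{shifted steps}.

\begin{theorem}[Monotonicity in the viscosity]\label{t:visc}
Let $\vr>\la$, and let the law of $h(0)$ be $\psi m$ with a bounded increasing cylinder function $\psi$. Then the law of $h(t)$ under $L^\nu$ is stochastically decreasing in $\nu$.
\end{theorem}

\subsection{The crossing weight}
Let $b$ be a second height function, with increments $\xi_i$, and put
\begin{equation}\label{eq:zeta}
\zeta_i=\one\{b_{i-1}>h_{i-1},\ b_i>h_i\}\Bigl(1-\frac{\mu(h_i-b_{i-1})\,\mu(b_i-h_{i-1})}{\mu(\om_i)\,\mu(\xi_i)}\Bigr).
\end{equation}
Then $\mu(\om_i)\mu(\xi_i)\zeta_i$ is the Karlin--McGregor determinant for one step of the pair $(h,b)$. Log-concavity gives $0\le\zeta_i\le1$, and $\zeta_i=1$ if $b_{i-1}>h_i$. Take densities $\vr'<\la'$, with associated $\delta',\kappa',m'$, and define the \emph{crossing weight}
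\[
\Phi(h)=\int\Bigl(1-\prod_{i\in\Z}\zeta_i\Bigr)\,m'(\mathrm db).
\]
It satisfies
\begin{equation}\label{eq:Phi}
m'\{b:b_i\le h_i\text{ for some }i\}\le\Phi(h)\le m'\{b:b_{i-1}\le h_i\text{ for some }i\}.
\end{equation}
Write $R_i(h)=m'\{b:b_{i-1}\le h_i\}$.

\begin{theorem}[Crossing inequality]\label{t:cross}
There is a constant $\nu_0<\infty$, depending only on the model, such that the following holds for every $\nu\ge\nu_0$ in case (A), and for $\nu=0$ in case (B). If the law of $h(0)$ has an increasing density with respect to $m$ and $\sum_i(\E R_i(h(0))^2)^{1/2}<\infty$, then under $L^\nu$
\[
e^{\kappa't}\,\E\,\Phi(h(t))\le\E\,\Phi(h(0)).
\]
\end{theorem}

\subsection{The mean height}
\begin{proposition}\label{p:mean}
Start from $\sigma^{\vr,\la}$.
\begin{itemize}
\item[(a)] Fix $t$. If $\vr-u$ and $\la-u$ are $O(N^{-1/3})$ and $\nu=O(N^{1/3})$, then $\sup_x|\E\hh^N_t(x)-\E\hh^N_0(x)|=O(1)$ under $L^\nu$. This also holds for the mirror process, with $-G$ and $-v$ in \eqref{eq:scale}.
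\item[(b)] In the setting of Theorem \ref{t:fan} there is a constant $C$ such that, for $t\ge1$, all $z$ near $u$ and $y=G'(z)t$,
\[
\E h_y(t)\ge zy-tG(z)-Ct^{1/3}.
\]
\end{itemize}
\end{proposition}

\section{The limit objects}\label{s:known}

We use the following properties of the directed landscape \cite{DOV}. It is continuous, and its law is invariant under translations and under reflection of space. For fixed $t$, the law of $(x,y)\mapsto\Lc(y,0;x,t)$ is invariant under exchanging $x$ and $y$. The variable $t^{-1/3}(\Lc(0,0;x,t)+x^2/t)$ has the GUE Tracy--Widom law. For each $t$ there is an a.s.\ finite $C$ with
\begin{equation}\label{eq:parab}
|\Lc(y,0;x,t)+(x-y)^2/t|\le C(1+|x|+|y|)^{1/2}\qquad(x,y\in\R).
\end{equation}
Hence $\Tc_t\fg_n\to\Tc_t\fg$ in $C(\R)$ whenever $\fg_n\to\fg$ in $C(\R)$ under a common upper bound $A(1+|x|)$.

\begin{known}[\cite{MQR}, with the variational formula of \cite{NQR}]\label{k:tasep}
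For the TASEP with $u=1/2$ and admissible data with limit $\fg$, the height $\hh^N_t$ converges in law to $\Tc_t\fg$, in the topology of local Hausdorff convergence of hypographs.
\end{known}

For $\ve>0$ and a space-time white noise $\dot W$, consider the KPZ equation
\begin{equation}\label{eq:kpz}
\partial_t\hh=\tfrac\ve2\,\partial_x^2\hh+\tfrac14(\partial_x\hh)^2+\sqrt{2\ve}\,\dot W .
\end{equation}
By its solution we mean $2\ve\bigl(\log\mathcal Z(Tt,x/(2\ve^2))+Tt/24\bigr)$, where $T=1/(4\ve^3)$ and $\mathcal Z$ solves $\partial_t\mathcal Z=\frac12\partial_x^2\mathcal Z+\mathcal Z\dot W$.

\begin{known}[\cite{W}; see also \cite{QS,V}]\label{k:wu}
If $\fg$ is continuous and $\|\fg\|<\infty$, the solution of \eqref{eq:kpz} at time $t$ started from $\fg$ converges in law in $C(\R)$ to $\Tc_t\fg$ as $\ve\to0$.
\end{known}

\begin{known}[\cite{GP}]\label{k:gp}
Let $\hh$ be a continuous process of tempered distributions such that each $\partial_x\hh_t$ is a white noise of variance $2$. Suppose that for every Schwartz function $\vp$
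\[
\hh_t(\vp)-\hh_0(\vp)-\frac\ve2\int_0^t\hh_s(\vp'')\di s-\Ac_t(\vp)
\]
is a continuous martingale with bracket $2\ve t\int\vp^2$, where $\Ac(\vp)$ has zero quadratic variation and
\begin{equation}\label{eq:energy}
\Ac_t(\vp)=\lim_{\eta\to0}\frac14\int_0^t\!\!\int\vp(x)\Bigl[\Bigl(\frac{\hh_s(x+\eta)-\hh_s(x)}\eta\Bigr)^2-\frac2\eta\Bigr]\di x\di s .
\end{equation}
Suppose also that the time reversals of $\partial_x\hh$ satisfy the corresponding equation with the opposite sign of the non-linear term. Then $\hh$ has the law of the solution of \eqref{eq:kpz}.
\end{known}

Let NW be the set of functions $\R\to\mathbb Q\cup\{-\infty\}$ that are finite exactly on a non-empty finite subset of $\mathbb Q$.

\begin{known}[{\cite[Theorem 1.2]{DZ}}]\label{k:dz}
Let $\Kc_{s,t}$, for $s\le t$ in a countable dense set, be random maps from NW to upper semicontinuous functions. Suppose that $\Kc_{s,t}\fn$ has the law of $\Tc_{s,t}\fn$, that the maps of disjoint time intervals are independent, and that they commute with adding rational constants. Suppose also that, for $s\le r<t$, $\fn'\le\Kc_{s,r}\fn$ implies $\Kc_{r,t}\fn'\le\Kc_{s,t}\fn$. Then there is a directed landscape for which a.s.\ $\Kc_{s,t}\fn=\Tc_{s,t}\fn$ for all $s<t$ and all $\fn$.
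\end{known}

\section{Particular examples}\label{s:ex}

Since $G$ is analytic, either it is affine or Theorems \ref{t:main} and \ref{t:scp} apply, to the process or to its mirror, at all densities outside a discrete set. In case (A) the flux tends to zero at $0$ and $K$, so it is affine only if it vanishes.

\paragraph{Generalized exclusion processes} Take $K<\infty$, $p(x,y)=x(K-y)$ and $q\equiv0$. The marginals are binomial, $G(u)=u(K-u)$ and $\chi=u(K-u)/K$. The theorems apply at every density, with $w=(\chi^2N)^{1/3}$.

The $2$-type model of \cite{BNTT,BN} has, after a shift of the occupation numbers, $K=2$, $q\equiv0$ and
\[
p(1,1)=c,\qquad p(1,0)=p(2,1)=\tfrac12,\qquad p(2,0)=1\qquad(0<c\le\tfrac12).
\]
For $c<1/16$ its flux is neither concave nor convex, and a step can produce two fans separated by a shock. Theorem \ref{t:fan} gives Airy$_2$ fluctuations inside both fans.

\paragraph{Zero-range processes} In case (B) we have $G=(\bar p-\bar q)e^\theta$ and $G''=(\bar p-\bar q)e^\theta(\chi-\chi_3)/\chi^3$, where $\chi_3$ is the third cumulant of $\Gamma^\theta$. If $\bar p\ne\bar q$, the flux is bounded and not constant, so it is not affine. No concavity of $f$ is needed, and jumps may go both ways.

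\section{Proofs}\label{s:proofs}

We first record some standard facts. Then we prove the results of Section \ref{s:add}, and after them the main theorems. Constants $C$ may change from line to line.

\subsection{Couplings and bridges}
Give $\nu S_i$ its own clocks, and resample by applying the quantile function to the mark. By attractiveness and log-concavity, every update of $h_i$ is an increasing function of $(h_{i-1},h_i,h_{i+1})$ that commutes with adding constants. So for two coupled processes, the new value of $h_i-h_i'$ lies between the smallest and the largest of the three old differences. Therefore the following properties are preserved in time:
\begin{itemize}
\item[(C1)] $h\le h'$;
\item[(C2)] $\om\le\om'$;
\item[(C3)] when $\nu=0$: there are no sites $i_1<i_2<i_3$ at which $h-h'$ has the strict signs $+,-,+$.
\end{itemize}
For (C3), note that a difference changes by at most one at a time, and can leave zero only towards the sign of a neighbor. By (C2), a process started from $\sigma^{\vr,\la}$ lies at each time between two i.i.d.\ configurations of densities $\vr$ and $\la$. We call this the \emph{sandwich}.

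A \emph{bridge} is the law proportional to $\prod\mu(\om_i)$ on heights in an interval with both end heights given. By (C1) for $S$, bridges increase stochastically with their end heights. By log-concavity they satisfy the FKG inequality. On a bridge of length $k$, the generator $S$ contracts the mean of $\sum_i\sin(\pi i/k)(h_i'-h_i)$ at rate $1-\cos(\pi/k)$. Together with (C1), this bounds its spectral gap from below by the same number, as in \cite{Wi}.

For $k\ge2$ let $G_k(z)$ be the mean of $j_1$ under a bridge on $[0,k]$ with slope $z$. The local limit theorem with its Edgeworth expansion (see \cite[Appendix 2]{KL} and \cite[Section 5]{GJS}) gives
\begin{equation}\label{eq:ens}
G_k(z)=G(z)-\frac{\chi(z)G''(z)}{2k}+O(k^{-3/2})
\end{equation}
uniformly for $z$ in compact subsets of $(0,K)$, where $\chi(z)$ is the variance at density $z$. For such slopes it also shows that the point probabilities of the midpoint of a bridge of length $2k$ are at most $C$ times those of the free walk of the same density. In particular they are at most $Ck^{-1/2}$.

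\subsection{Time reversal and viscosity}

\begin{proof}[Proof of Proposition \ref{p:rev}]
The marginal $m_n$ of $m$ on $(h_i)_{|i|\le n}$ is proportional to
\[
\exp\bigl(\theta(\la)h_n-\theta(\vr)h_{-n}\bigr)\prod_{-n<i\le n}\mu(\om_i).
\]
So the conditional laws of $m$ on intervals are bridges, and each $S_i$ is self-adjoint in $L^2(m)$. By \eqref{eq:rev} and \eqref{eq:cyc}, the adjoint of $L_i$ is
\begin{equation}\label{eq:adj}
L_i^*+g(\om_{i+1})-g(\om_i),
\end{equation}
where $L_i^*$ has the mirror rates. Let $\gamma(\theta)$ be the mean of $g$ under $\Gamma^\theta$. In equilibrium, \eqref{eq:adj} gives $G=\E L_0\om_1=\mathbf{Cov}(\om_1,g(\om_1))=\gamma'(\theta)$. Hence $\kappa=\gamma(\theta(\la))-\gamma(\theta(\vr))$.

Define a chain on $(h_i)_{|i|\le n}$ with generator $L^{(n)}+\nu S^{(n)}$. Here $S^{(n)}=\sum_{|i|<n}S_i$ and $L^{(n)}=\sum_{|i|\le n}L_i$, with the two boundary rates averaged over $\om_{-n}\sim\Gamma^{\theta(\vr)}$ and $\om_{n+1}\sim\Gamma^{\theta(\la)}$. These are bounded operators, and the chain satisfies (C1). Summing \eqref{eq:adj} and averaging shows that the adjoint of $L^{(n)}$ in $L^2(m_n)$ is $L^{*(n)}+\kappa$. This proves the identity for the chain.

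The clocks have bounded rates. So on a fixed window and up to time $t$, the chain agrees with the infinite system with probability tending to one as $n\to\infty$. The identity therefore holds for indicators that fix finitely many heights at both times, and these determine both measures. Finally, $\psi m$ evolves into $\psi_tm$ with $\psi_t(h)=e^{\kappa t}\E_h^*\psi(h(t))$, which inherits monotonicity by (C1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:visc}]
Let $F$ be a bounded increasing cylinder function. In the finite chain put $F_s(h)=\E_hF(h(s))$. Duhamel's formula gives
\[
\frac{\mathrm d}{\mathrm d\nu}\int\psi F_t\di m_n=\int_0^t\sum_{|i|<n}\int\psi_s\,S_iF_{t-s}\di m_n\di s .
\]
Given all heights other than $h_i$, the mean of $\psi_sS_iF_{t-s}$ is minus the covariance of two increasing functions of $h_i$. So the derivative is at most zero. Now let $n\to\infty$.
\end{proof}

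\subsection{The crossing inequality}

The theorem reduces to a statement about two steps. Fix $h_{i-1}<b_{i-1}$ and $h_{i+1}<b_{i+1}$. Put $\pi(x)=\mu(x-h_{i-1})\mu(h_{i+1}-x)$. On the support of $\pi$, which is a finite interval, define
\[
M(x)=\sum_{b_i}\mu(\xi_i)\zeta_i\cdot\mu(\xi_{i+1})\zeta_{i+1}\Big|_{h_i=x}.
\]
A dot denotes the derivative at $\ve=0$ when $\mu$ is replaced by $(1-\ve g)\mu$ in all factors that belong to step $i$, and by $(1+\ve g)\mu$ in those that belong to step $i+1$.

\begin{lemma}\label{l:local}
For $\nu$ as in Theorem \ref{t:cross} and every increasing $\psi$,
\[
\sum_x\pi(x)\psi(x)\,(L_i^\nu M+\dot M)(x)\ge0 .
\]
\end{lemma}

\begin{proof}
Define
\[
\Theta(x)=\sum_{y>x}\pi(y)(L_iM+\dot M)(y),\qquad \Theta^S(x)=\sum_{y>x}\pi(y)S_iM(y).
\]
By summation by parts it is enough to show that both vanish for $x$ below the support of $\pi$, and that $\Theta(x)+\nu\Theta^S(x)\ge0$ when $x$ and $x+1$ are in the support.

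\emph{An exact formula.} Let
\[
U_1(y)=\mu(y-h_{i-1}),\quad U_2(y)=\mu(y-b_{i-1}),\quad V_1(y)=\mu(h_{i+1}-y),\quad V_2(y)=\mu(b_{i+1}-y).
\]
For $k,l\in\{1,2\}$, the product $\pi_{kl}=U_kV_l$ is the weight of a two-step path from the $k$th left end to the $l$th right end, and $\pi=\pi_{11}$. Fix $x$ and put $\Pi_{kl}=\sum_{y>x}\pi_{kl}(y)$. By \eqref{eq:zeta},
\[
\pi(y)M(y)=\sum_{y'>y}\bigl(U_1(y)U_2(y')-U_2(y)U_1(y')\bigr)\bigl(V_1(y)V_2(y')-V_2(y)V_1(y')\bigr).
\]
If $\pi(y)=0$, log-concavity shows that both products in one of the brackets vanish, and this persists under the perturbation. The Cauchy--Binet formula thus gives, also for the perturbed weights,
\begin{equation}\label{eq:cb}
\sum_{y>x}\pi(y)M(y)=\det\Pi .
\end{equation}

Let the middle height of each of the four paths move according to $L_i$. Let $A_{kl}$ be $\pi_{kl}(x)$ times the rate of $x\to x+1$, and let $D_{kl}$ be $\pi_{kl}(x+1)$ times the rate of $x+1\to x$. By \eqref{eq:adj}, $\dot\pi_{kl}(y)$ is the net flow of the measure $\pi_{kl}$ into $y$. Consequently
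\[
\dot\Pi=A-D,\qquad\sum_{y>x}(\pi L_iM-\dot\pi M)(y)=D_{11}M(x)-A_{11}M(x+1).
\]
Write $\langle A\rangle=A_{11}\Pi_{22}+A_{22}\Pi_{11}-A_{12}\Pi_{21}-A_{21}\Pi_{12}$. Differentiating \eqref{eq:cb}, we obtain
\begin{equation}\label{eq:Theta}
\Theta(x)=\bigl[\langle A\rangle-A_{11}M(x+1)\bigr]+\bigl[D_{11}M(x)-\langle D\rangle\bigr].
\end{equation}
For very negative $x$ we have $A=D=0$, so $\Theta$ vanishes below the support. The same is clear for $\Theta^S$.

\emph{The sign.} Let $x$ and $x+1$ be in the support. Let $\alpha_0\le\alpha_1$ be the values of $U_2/U_1$ at these two points, and $\beta_0\le\beta_1$ those of $V_2/V_1$. On the rectangle $[\alpha_0,\alpha_1]\times[\beta_0,\beta_1]$ define
\[
P(\alpha,\beta)=\sum_{y>x}(U_2-\alpha U_1)(y)\,(V_2-\beta V_1)(y).
\]
All factors are non-negative by log-concavity, so $P$ decreases in each variable. Also $M(x)=P(\alpha_0,\beta_0)$ and $M(x+1)=P(\alpha_1,\beta_1)$. If
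\begin{equation}\label{eq:rank}
A=A_{11}\begin{pmatrix}1&\beta\\ \alpha&\alpha\beta\end{pmatrix}\quad\text{for some $(\alpha,\beta)$ in the rectangle,}
\end{equation}
then $\langle A\rangle=A_{11}P(\alpha,\beta)$. Hence $\Theta(x)\ge0$ whenever both $A$ and $D$ have this form.

In case (B), $A_{kl}=\bar q\,U_k(x)V_l(x+1)$ and $D_{kl}=\bar p\,U_k(x)V_l(x+1)$. So \eqref{eq:rank} holds with $(\alpha_0,\beta_1)$, and the proof is complete.

In case (A), use \eqref{eq:rev} to write each $A_{kl}$ both as $\pi_{kl}(x)$ times a rate and as $\pi_{kl}(x+1)$ times a rate. By attractiveness the first rate increases in $k$ and $l$, and the second decreases. Thus
\begin{equation}\label{eq:between}
\alpha_0A_{1l}\le A_{2l}\le\alpha_1A_{1l},\qquad\beta_0A_{k1}\le A_{k2}\le\beta_1A_{k1}.
\end{equation}
The same argument applies to $D$. Since $M$ is decreasing,
\[
\Theta^S(x)=\Bigl(\sum\pi\Bigr)^{-1}\sum_{y'\le x<y}\pi(y')\pi(y)\bigl(M(y')-M(y)\bigr)\ge0 .
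\]
Suppose $\Theta^S(x)=0$. Then $M(x)=M(x+1)$, and the term $y=x+1$ of $P$ forces $(\alpha_1-\alpha_0)(\beta_1-\beta_0)=0$. Now \eqref{eq:between} shows that $A$ and $D$ have the form \eqref{eq:rank}, so $\Theta(x)\ge0$. As $K<\infty$, the pair $(\Theta(x),\Theta^S(x))$ takes only finitely many values over all choices of $x$ and of the four ends. Hence $\Theta+\nu\Theta^S\ge0$ for all $\nu$ above some $\nu_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cross}]
Let $\Phi_n$ be defined like $\Phi$, with the product restricted to $-n<i\le n$. All products below have this range. Let $\mu(\xi_i)\zeta'_i$ be the derivative of $\mu(\xi_i)\zeta_i$ under $\mu\to(1+\ve g)\mu$, and put
\[
X_i(h)=\int\Bigl(g(\xi_i)-\zeta_i'\prod_{k\ne i}\zeta_k\Bigr)\,m'(\mathrm db).
\]
Since $g$ is bounded, \eqref{eq:zeta} gives $|\zeta_i'-g(\xi_i)\zeta_i|\le C(1-\zeta_i)$. Also $\int(1-\zeta_i)\di m'\le R_i$. Therefore the integral converges absolutely, and
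\begin{equation}\label{eq:X}
X_i=\int g(\xi_i)\Bigl(1-\prod\zeta_k\Bigr)\di m'+O(R_i).
\end{equation}
Raising $h_i$ by one multiplies $R_i$ by $e^{|\delta'|}$, and in the cases considered the jumps of $h_i$ are bounded. By the Cauchy--Schwarz inequality, $\sum_i\E\sup_{s\le t}R_i(h(s))<\infty$. This justifies the expectations below.

Let $|i|<n$, and sum over $b_i$ first in $L_i^\nu\Phi_n+X_{i+1}-X_i$. The term $g(\xi_{i+1})-g(\xi_i)$ sums to zero. What remains is an integral of $-(L_i^\nu M+\dot M)$ against non-negative weights that do not depend on $h_i$. The density of $h(s)$ is increasing by Proposition \ref{p:rev}, so Lemma \ref{l:local} gives
\[
\E\,(L_i^\nu\Phi_n+X_{i+1}-X_i)(h(s))\le0 .
\]
We sum over $|i|<n$, and only $X_n-X_{-n+1}$ is left of the $X$ terms. Removing $\zeta_n$ from \eqref{eq:X} costs $O(R_n)$, and then $\xi_n$ is independent of the other factors. Thus $X_n=\gamma(\theta(\la'))\Phi_n+O(R_n)$. In the same way $X_{-n+1}=\gamma(\theta(\vr'))\Phi_n+O(R_{-n+1})$. The terms $L^\nu_{\pm n}\Phi_n$ are also $O(R_n+R_{-n+1})$. Hence
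\[
\frac{\mathrm d}{\mathrm ds}\E\,\Phi_n(h(s))\le-\kappa'\,\E\,\Phi_n(h(s))+C\,\E\,(R_n+R_{-n+1})(h(s)).
\]
Integrate this and let $n\to\infty$.
\end{proof}

\subsection{The mean height}

\begin{proof}[Proof of Proposition \ref{p:mean}]
We may assume $\vr\ne\la$. We start from the shifted step, which only adds a constant to $H_i(t)=\E h_i(t)$. The density of $h(t)$ is then monotone. Hence $\Delta H_i=2\E S_ih_i$ has the same sign for all $i$, and $H$ is concave if $\vr>\la$. By the sandwich, $\sum_i|\Delta H_i|\le|\vr-\la|$.

Let $r\ge4$ be a power of two and consider the block $(i-r/2,i+r/2]$. Let $\bar H_i$ and $\bar\jmath$ be the averages of $H_k$ and of $\E j_k$ over those $k$ with $|k-i|<r/2$ and $k-i$ odd. Let $\bar z$ be the mean density of the block, and $\bar c=r^{-1}\sum_{|k-i|<r/2}|\Delta H_k|$. Then
\begin{equation}\label{eq:Hbar}
\partial_t\bar H_i=-\bar\jmath+\tfrac\nu2\Delta\bar H_i,\qquad
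\bar z=\tfrac12(\bar H_{i+1}-\bar H_{i-1}),\qquad
2\bar c\le|\bar H_{i+2}-2\bar H_i+\bar H_{i-2}|.
\end{equation}
We estimate $\bar\jmath$ by halving the block repeatedly.

\emph{One halving.} Take a dyadic sub-block of length $2k$ with midpoint $n$. Let $z_1,z_2$ be the empirical densities of its halves and $z=(z_1+z_2)/2$. Let $\tilde\Pb$ be the law obtained by resampling the inside of the sub-block from the bridge. Put
\[
d=|\E h_n-\tilde\E h_n|=|H_n-\tfrac12(H_{n-k}+H_{n+k})|.
\]
The average of $d$ over the sub-blocks of this length is at most $2k^2\bar c$. We claim that every bounded function $Y$ of $(z_1,z_2)$ satisfies
\begin{align}
(\E-\tilde\E)Y&\le2\|Y\|_\infty\,d,\label{eq:crude}\\
(\E-\tilde\E)Y&\le C\bigl(\|Y^+\|_{L^4(\Pb)}+\|Y\|_{L^4(\tilde\Pb)}+k^{-1}\|Y\|_\infty\bigr)\bigl(d/\sqrt k\bigr)^{3/4}.\label{eq:fine}
\end{align}
To see this, condition on the heights at the ends of the sub-block and outside it. Let $\pi$ be the bridge law of $h_n$, with mean $\bar x$. Since bridges are monotone in their ends, the conditional law of $h_n$ has a monotone density with respect to $\pi$. Write it as a constant plus $\sum_yc_y\one\{x>y\}$, with all $c_y$ of one sign. Its total variation distance from $\pi$ is at most $\sum_y|c_y|\,\pi(x>y)\,\pi(x\le y)$. The absolute shift of the mean is the same sum with the extra factors
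\[
\pi(x\mid x>y)-\pi(x\mid x\le y)\ge\max\bigl(1,\tfrac12\pi|x-\bar x|\bigr).
\]
The shift always has the same sign, so its expected absolute value is $d$. This proves \eqref{eq:crude}.

Fix compact intervals $J_0\subset J\subset(0,K)$, such that $J_0$ is a neighborhood of the interval between $\la$ and $\vr$, and $J$ is a neighborhood of $J_0$. On $\{z\in J_0\}$ we have $\pi|x-\bar x|\ge\sqrt k/C$. So on this event the total variation distance is at most $Cd/\sqrt k$. Apply H\"older's inequality to $\int Y^+\di(\Pb-\tilde\Pb)^++\int Y^-\di(\tilde\Pb-\Pb)^+$, where the measures are the laws of $(z_1,z_2)$ restricted to this event. By the sandwich, the complement contributes at most $C\|Y\|_\infty\min(d,e^{-k/C})$. This proves \eqref{eq:fine}.

Now take
\[
Y=\tfrac12\bigl(G_k(z_1)+G_k(z_2)\bigr)-G_{2k}(z),
\]
with the first term replaced by $j_n$ when $k=1$. Then $\tilde\E Y=0$ by exchangeability. The averages of $\E Y$, summed over $k$, telescope to $\bar\jmath-\E G_r$, where $G_r$ is evaluated at the density of the whole block. Under both laws $z_1,z_2\in J$ except with probability $Ce^{-k/C}$. In that case $|Y|\le C/k+C(z_1-z_2)^2$ by \eqref{eq:ens}. Hence $\|Y\|_{L^4(\tilde\Pb)}\le C/k$. If also $\|Y^+\|_{L^4(\Pb)}\le C/k$, then by Jensen's and Young's inequalities the bounds \eqref{eq:fine} add up to at most
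\begin{equation}\label{eq:sum}
C\sum_{k<r\text{ dyadic}}k^{-1}(k^{3/2}\bar c)^{3/4}\le Cr^{1/8}\bar c^{\,3/4}\le C(r^{-1}+r^{1/2}\bar c).
\end{equation}

\emph{Part (a).} Take $r\in[\ell,2\ell)$. Then $\bar c$ and $\Delta\bar H$ are $O(\ell^{-3/2})$. The sandwich gives $\|z_1-z_2\|_{L^8(\Pb)}\le Ck^{-1/2}$, so \eqref{eq:sum} applies to both $Y$ and $-Y$. It also gives $\E G_r=G(u)+v(\bar z-u)+O(1/\ell)$. By \eqref{eq:Hbar}, the linear interpolation of $\bar H$ satisfies
\[
(\partial_t+v\partial_x)\bar H=uv-G(u)+O(1/\ell).
\]
Integrate along characteristics up to time $Nt$. Since $N/\ell=O(w)$ and $|H-\bar H|\le r|\vr-\la|=O(w)$, the claim follows. The sign of $G''$ was not used.

\emph{Part (b).} Choose $J$ so small that \eqref{eq:tangent} holds on it. There is a smooth function $e\ge0$ on $J$ that vanishes near $u$, such that $(G+e)''<0$ and $e^{1/64}$ is Lipschitz. Indeed, let $G+e$ equal $G$ on a short interval around $u$. Outside that interval, let it stay so close to the tangent at $u$ that it lies strictly above $G$, with $e$ vanishing to order exactly $64$ at the two ends. Extend $e$ to a bounded non-negative function. Fix $\tau>1$ such that $\hat G=G+\tau e$ still has $\hat G''<0$ on $J$.

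Let $k_0$ be a power of two comparable to $r^{1/4}$. By \eqref{eq:crude}, the levels $k<k_0$ contribute at most $Cr^{1/2}\bar c$. For $k\ge k_0$ we replace $G_k$ in the telescoping sum by $G_k+\tau_ke$, where $\tau_{k_0}=1$ and $\tau_{2k}=(1+C_1k^{-1/8})\tau_k$. This gives an upper bound because $e\ge0$. For large $r$ all $\tau_k$ lie in $[1,\tau]$. If $z,z_1\in J$ and $|z_1-z|\le k^{-1/4}$, the Lipschitz property gives
\[
e(z_1)\le(1+C_1k^{-1/8})\,e(z)+Ck^{-8}
\]
for a suitable $C_1$. So the new $Y$ has $\tilde\E Y\le Ck^{-8}$, and these terms add up to $O(r^{-2})$.

Adding $(\tau_{2k}-\tau_k)e(z)$ to $Y$ does not change $(\E-\tilde\E)Y$. When $z_1,z_2\in J$, the resulting function is at most $C/k$, by concavity of $G+\tau_ke$ and \eqref{eq:ens}. Its absolute value is again at most $C/k+C(z_1-z_2)^2$. Thus \eqref{eq:sum} applies. Using Jensen's inequality at the top level, we get
\begin{equation}\label{eq:flux}
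\bar\jmath\le\hat G(\bar z)+C(r^{-1}+r^{1/2}\bar c).
\end{equation}

We finish with a maximum principle. The function $W(t,x)=\min_{\la\le z\le\vr}\{zx-t\hat G(z)\}$ satisfies $\partial_tW=-\hat G(\partial_xW)$, and $\partial_xW$ is $(C/t)$-Lipschitz in $x$. For $t$ above a large constant take $r\in[t^{2/3},2t^{2/3})$, and let $D(t)=\sup_i(W(t,i)-\bar H_i(t))^+$. By finite speed of propagation and $\hat G\ge G$, we have $\limsup_{|i|\to\infty}(W-\bar H)\le0$, locally uniformly in $t$. So $D$ is finite, and it is attained when it is positive. At a maximizer, concavity of $\bar H$ and \eqref{eq:Hbar} give $\bar c\le C/t$ and $\bar z=\partial_xW+O(1/t)$. By \eqref{eq:flux}, $D'\le Ct^{-2/3}$ almost everywhere while $r$ is constant. When $r$ doubles, $\bar H_i$ is replaced by $(\bar H_{i-r/2}+\bar H_{i+r/2})/2$, which raises $D$ by at most $Cr^2/t\le Ct^{1/3}$. The doubling times grow geometrically, so $D(t)\le Ct^{1/3}$. Finally $H\ge\bar H$, and $W(t,y)=zy-tG(z)$ for $z$ near $u$ and $y=G'(z)t$.
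\end{proof}

\subsection{The weakly asymmetric limit}

\begin{lemma}\label{l:weak}
Fix $\ve,t>0$ and let $\nu=\ve\ell^2/N$. Under $L^\nu$ and $\sigma^{u,u}$, the pair $(\hh_0^N,\hh_t^N)$ converges in law in $C(\R)^2$ to $(\hh_0,\hh_t)$, where $\hh$ solves \eqref{eq:kpz} with $\hh_0=\sqrt2B$.
\end{lemma}

\begin{proof}
We check the hypotheses of Theorem \ref{k:gp} by the method of \cite{GJ,GJS}. For a Schwartz function $\vp$ put $\vp_i=\vp((i-vNs)/\ell)$ at rescaled time $s$. Let $\hh_s^N(\vp)$ be the corresponding Riemann sum for $\int\vp\,\hh^N_s$. Note that $N/(\ell w)=1/(\chi|G''(u)|)$. Dynkin's formula and a summation by parts in the transport term give
\[
\hh^N_t(\vp)=\hh^N_0(\vp)+\frac\ve2\int_0^t\hh^N_s(\vp'')\di s+\Ac^N_t+\mathcal M^N_t+o(1),\qquad
\Ac^N_t=\frac1{\chi G''(u)}\int_0^t\sum_i\vp_iV_i\di s .
\]
Here $V_i=j_i-G(u)-v(\om_i-u)$, $\mathcal M^N$ is a martingale, and the error tends to zero in $L^2$ uniformly on bounded time intervals. A resampling changes $h_i$ by an amount with second moment $\chi$ and finite moments of all orders. By stationarity and the law of large numbers, the bracket of $\mathcal M^N$ tends to $2\ve t\int\vp^2$. The jumps of $L$ do not contribute, because $\nu\to\infty$. So $\mathcal M^N$ converges to a Brownian motion.

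Let $z_i^k$ be the density on $[i,i+k)$ and $V_i^k=\E[V_i\mid z_i^k]$. By \eqref{eq:ens}, $\|V_i^k\|_2\le C/k$ and
\begin{equation}\label{eq:second}
\bigl\|V_i^k-\tfrac12G''(u)\bigl((z_i^k-u)^2-\chi/k\bigr)\bigr\|_2\le Ck^{-3/2}.
\end{equation}
The Dirichlet form of $NL^\nu$ dominates that of $\ve\ell^2S$. So the Kipnis--Varadhan inequality \cite[Lemma 4.3]{CLO} gives
\[
\E\Bigl(\int_0^tY_s\di s\Bigr)^2\le\frac C{\ve\ell^2}\int_0^t\|Y_s\|_{-1}^2\di s,\qquad\|Y\|_{-1}^2=\sup_F\E[2YF+F\,SF].
\]
The difference $V_i^k-V_i^{2k}$ is centered under every bridge on its block. The spectral gap bound, and the fact that each site lies in $2k$ blocks, give $\|\sum_i\vp_i(V_i^k-V_i^{2k})\|_{-1}^2\le Ck\ell$. The same bound holds for the first step $V_i-V_i^2$ and for a last, incomplete doubling. Summing over the scales yields
\begin{equation}\label{eq:bg}
\E\Bigl(\int_0^t\sum_i\vp_i(V_i-V_i^r)\di s\Bigr)^2\le Ctr/\ell .
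\end{equation}
The integral of $\sum_i\vp_iV_i^r$ has second moment at most $Ct^2\ell/r$. Choosing $r$ of order $\ell\sqrt t$, or using the bound $Ct^2\ell$ when $t\le\ell^{-2}$, we get $\E|\Ac^N_{s+t}-\Ac^N_s|^2\le Ct^{3/2}$. This gives tightness, continuity of the limits, and zero quadratic variation of $\Ac$. Choosing $r=\lfloor\eta\ell\rfloor$ in \eqref{eq:second} and \eqref{eq:bg} gives \eqref{eq:energy}, with mean square error at most $Ct\eta$. The reversed process is the mirror process, so it satisfies the same statements with $-G$. Theorem \ref{k:gp} now identifies the limit. At a fixed time the increments form a random walk, so the convergence also holds in $C(\R)$.
\end{proof}

\subsection{Reduction to small steps}

In this subsection $t>0$ is fixed, and the generator is $L^{\nu_N}$ with any sequence $\nu_N=O(N^{1/3})$. For $a\ne0$, the \emph{$a$-step} is $\sigma^{\vr,\la}$ with $\theta(\vr)=\theta(u)+a/w$ and $\theta(\la)=\theta(u)-a/w$. Thus $\delta=2a/w$. By Donsker's theorem and the maximal inequality, $\hh_0^N$ converges in law, also in the norm $\|\cdot\|$, to
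\[
\fB_a(x)=\sqrt2B(x)-2a|x| .
\]
Let $\fm_a$ be the infinite measure of $\fB_a+c$, where $c$ has the weight $2|a|e^{-2ac}\di c$.

Put $k=\lfloor vNt\rfloor$. Moving the corner of the step from $0$ to $k$ in the definition of $m$, and weighting $h_k$ instead of $h_0$, gives the same measure divided by $(Z(\theta(\vr))/Z(\theta(\la)))^k$. Hence the image of $e^{\kappa Nt}m$ under the rescaling \eqref{eq:scale} at time $t$ is the rescaled $a$-step, shifted by $c$ in a lattice of mesh $1/w$ with weight $\Lambda_Ne^{-2ac}$. Here
\[
\log\Lambda_N=-\int_{\theta(\la)}^{\theta(\vr)}\bigl[Nt\bigl(G(\vr(\theta))-G(u)\bigr)-k\bigl(\vr(\theta)-u\bigr)\bigr]\di\theta\longrightarrow\tfrac23a^3t
\]
by Taylor's formula. In particular,
\begin{equation}\label{eq:image}
\text{the image of }|\delta|e^{\kappa Nt}m\text{ converges to }e^{2a^3t/3}\,\fm_a,
\end{equation}
weakly on sets where the value at $0$ is bounded.

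\begin{lemma}\label{l:step}
For the $a$-step, $\hh^N_t$ is tight in $C(\R)$ and $\|\hh^N_t\|$ is tight. Every limit point $\hh$ satisfies
\begin{equation}\label{eq:eigen}
\E\bigl[e^{2a\hh(0)}\vp(\hh-\hh(0))\bigr]=e^{2a^3t/3}\,\E\vp(\fB_a)\qquad\text{for all measurable }\vp\ge0 .
\end{equation}
The same identity holds for $\hh=\Tc_t\fB_a$.
\end{lemma}

\begin{proof}
Start the mirror process from the $a$-step with its corner at $k$ and $h_k=0$. Let $X^*=(h_0(Nt)+uk-NtG(u))/w$ be its rescaled height at site $0$. Apply Proposition \ref{p:rev} with a factor $\one\{h_0(0)=0\}$ in $\Psi$, and use the description of $m$ above. For $F,\vp\ge0$ this gives
\begin{equation}\label{eq:ejs}
\E\bigl[e^{2a\hh^N_t(0)}F(\hh^N_t(0))\,\vp(\hh_t^N-\hh^N_t(0))\bigr]=\Lambda_N\,\E^*\bigl[F(-X^*)\,\vp(\hh_0^N)\bigr],
\end{equation}
where on the right $\hh_0^N$ is the initial step seen from its corner. In particular $\E e^{2a\hh^N_t(0)}=\Lambda_N$ and $\E^*e^{2aX^*}=1/\Lambda_N$. This controls one tail of each variable, and their means are bounded by Proposition \ref{p:mean}(a). So both are bounded in $L^1$.

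The sandwich now gives the two tightness claims. Taking $F=\one\{|\cdot|>R\}$ in \eqref{eq:ejs} shows that $e^{2a\hh_t^N(0)}$ is uniformly integrable. We can therefore pass to the limit with $F=1$ and $\vp$ bounded and continuous, which proves \eqref{eq:eigen}. The TASEP satisfies Assumption \ref{as}, so the last statement follows from Theorem \ref{k:tasep}.
\end{proof}

We use two consequences of \eqref{eq:eigen}. First, $\E e^{2a\hh(x)}=e^{2a^3t/3}$ for every $x$. Second, $\Tc_t$ maps $\fm_a$ to $e^{2a^3t/3}\fm_a$.

A \emph{test functional} is a bounded continuous non-negative function on $C(\R)$ that depends only on a compact interval. We say that an admissible sequence with limit $\fg$ satisfies the \emph{upper bound} if
\[
\limsup_N\E[\vp(\hh_0^N)F(\hh_t^N)]\le\E[\vp(\fg)F(\Tc_t\fg)]
\]
for all test functionals $\vp,F$ with $F$ increasing. The \emph{lower bound} is the reverse inequality with $\liminf$. Increasing test functionals span an algebra that strongly separates points, so they are convergence determining \cite[Theorem 3.4.5]{EK}. The two bounds together are therefore equivalent to \eqref{eq:conv}.

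\begin{lemma}\label{l:reduce}
If the upper bound holds for the $a$-step for every $a>0$, then \eqref{eq:conv} holds for every admissible sequence.
\end{lemma}

\begin{proof}
We first show that either bound for an $a$-step implies \eqref{eq:conv} for it. Let $(\fB_a,\hh)$ be a limit point. Given $\fB_a$, the laws of $\hh$ and $\Tc_t\fB_a$ are stochastically ordered, so they have an ordered coupling. For each $x$ they give the same finite mean to $e^{2a\hh(x)}$. Hence they coincide.

Next we show that \eqref{eq:conv} for all $a$-steps with $a>0$ implies the lower bound for every admissible sequence. By Skorokhod's representation and Fatou's lemma we may assume that $\hh_0^N\to\fg$ are deterministic, with $\|\hh_0^N\|\le A$. Let $2a=A+1$, $0<\ve<1$ and $R>0$. Choose a continuous $\fu\le\fg-\ve$ with $\|\fu\|\le2a$, equal to $\fg-\ve$ on $[-R,R]$ and to $-2a(1+|x|)$ for $|x|\ge R+1$. For large $N$, all functions in a small $\|\cdot\|$-ball around $\fu$ lie below $\hh_0^N$. This ball has positive probability for $\fB_a+\fu(0)$.

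Let $\tilde\hh^N$ start from the $a$-step raised by $\lfloor w\fu(0)\rfloor$. Let $\vp\ge0$ be bounded, $\|\cdot\|$-continuous, supported in the ball and positive at $\fu$. By (C1),
\[
\E F(\hh_t^N)\ge\frac{\E[\vp(\tilde\hh_0^N)F(\tilde\hh_t^N)]}{\E\vp(\tilde\hh_0^N)}.
\]
Let $N\to\infty$ and then shrink the ball. This gives $\liminf\E F(\hh_t^N)\ge\E F(\Tc_t\fu)$. Letting $R\to\infty$ and $\ve\to0$ proves the lower bound.

In particular the lower bound holds for the $a$-steps with $a<0$, so they satisfy \eqref{eq:conv}. Repeating the last argument with these steps placed above $\hh_0^N$ gives the upper bound for every admissible sequence.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{t:main}]
\emph{Step 1: diverging viscosity.} Fix $t$. By Lemma \ref{l:weak} and Theorem \ref{k:wu}, we can let $\ve_N\to0$ so slowly that $\nu_N=\ve_N\ell^2/N\to\infty$ and \eqref{eq:conv} holds under $L^{\nu_N}$ for $\sigma^{u,u}$.

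Let $a>0$. Modify the $a$-step by using the density $u$ outside $[-R\ell,R\ell]$. The density of the modified law with respect to $\sigma^{u,u}$ is proportional to $\exp(-a\hh_0^N(R)-a\hh_0^N(-R))$, up to rounding. It is continuous and bounded in $L^2$, so the modified law also satisfies \eqref{eq:conv}. The modified profile can be coupled above the $a$-step, with equality on $[-R,R]$. Letting $R\to\infty$ gives the upper bound for the $a$-step. By Lemma \ref{l:reduce}, \eqref{eq:conv} holds under $L^{\nu_N}$ for all admissible data.

\emph{Step 2: fixed viscosity.} Fix $\nu\ge\nu_0$ in case (A), and $\nu=0$ in case (B). Let $m$ belong to the $a$-step with $a>0$. Let $\vp\ge1$ be an increasing test functional that depends on finitely many points, and put
\[
\psi=\delta\,\one\{h_0\ge0\}\,\vp(\hh_0^N).
\]
Start from the normalization of $\psi m$. This is admissible, with a limit $\fg$ whose law is proportional to $\one\{\fg(0)\ge0\}\vp\,\fm_a$. Let $X^N$ and $Y^N$ be $\hh_t^N$ under $L^\nu$ and $L^{\nu_N}$ respectively. By Theorem \ref{t:visc} we can couple them so that $X^N\ge Y^N$. By Step 1, $Y^N\Rightarrow Y=\Tc_t\fg$. We show that $X^N-Y^N\to0$.

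Let $a'=a/4$, let $m'$ belong to the $(-a')$-step, and define
\[
\Cc(\fg)=\fm_{-a'}\{\fb:\fb<\fg\text{ somewhere}\}=\E\bigl[e^{2a'\sup(\fg-\fB_{-a'})}\,\big|\,\fg\bigr],
\]
with $\fB_{-a'}$ independent of $\fg$. We have $\fb<\Tc_t\fg$ somewhere exactly when
\[
\sup_y\Bigl\{\fg(y)+\sup_x\bigl[\Lc(y,0;x,t)-\fb(x)\bigr]\Bigr\}>0 .
\]
Under $\fm_{-a'}$ the function $-\fb$ has the measure $\fm_{a'}$. By the symmetry of $\Lc$ and \eqref{eq:eigen}, the inner supremum has the measure $e^{2a'^3t/3}\fm_{a'}$. Hence
\begin{equation}\label{eq:equal}
\E\,\Cc(Y)=e^{2a'^3t/3}\,\E\,\Cc(\fg).
\end{equation}

To apply Theorem \ref{t:cross}, let $h$ be the shifted $a$-step and $b$ an independent $(-a')$-step. The bounded factor $\vp$ does not affect the following estimates. As $i$ moves away from the origin, $e^{a(h_i-b_{i-1})/w}$ is multiplied by independent factors with mean
\[
\exp\bigl(-\chi aa'/w^2+O(w^{-3})\bigr)<1 .
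\]
Its mean near the origin is bounded, because $h_0$ is geometric with rate $2a/w$. Now $R_i(h)$ is a constant times the average over $b$ of $e^{a(h_i-b_{i-1})/(2w)}$. So the summability hypothesis of Theorem \ref{t:cross} holds. The maximal inequality also bounds the tail of $\max_i(h_i-b_{i-1})/w$ by $Ce^{-ax}$. With \eqref{eq:Phi} and Donsker's theorem this gives $|\delta'|\,\E\,\Phi(h(0))\to\E\,\Cc(\fg)<\infty$.

Let $\fm^N$ be the image of $e^{2a'^3t/3}|\delta'|e^{\kappa'Nt}m'$ under the rescaling at time $t$. By \eqref{eq:image} it converges to $\fm_{-a'}$. Theorem \ref{t:cross}, \eqref{eq:Phi} and \eqref{eq:equal} yield
\begin{equation}\label{eq:sharp}
\limsup_N\E\,\fm^N\{\fb:\fb\le X^N\text{ somewhere}\}\le\E\,\Cc(Y)<\infty .
\end{equation}
Let $E_N=\{\max_{[-R,R]}(X^N-Y^N)>\ve\}$. Take any subsequence along which $(Y^N,\one_{E_N})\Rightarrow(Y,\one_E)$. For $R'>R$, the set in \eqref{eq:sharp} contains $\{\fb<Y^N\text{ somewhere on }[-R',R']\}$. On $E_N$ it also contains the disjoint set
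\[
\{\fb>Y^N\text{ on }[-R',R'],\ \ \fb<Y^N+\ve\text{ on }[-R,R]\}.
\]
Both conditions are open in $(\fb,Y^N)$. Use the portmanteau theorem and Fatou's lemma, and then let $R'\to\infty$. The first set already contributes $\E\,\Cc(Y)$, so
\[
\E\bigl[\one_E\,\fm_{-a'}\{\fb>Y\text{ on }\R,\ \fb<Y+\ve\text{ on }[-R,R]\}\bigr]=0 .
\]
The measure in this expression is a.s.\ positive. Indeed, $\Cc(Y)<\infty$ implies $\sup(Y-\fB_{-a'})<\infty$. So if $\fb(\pm(R+1))$ are large enough, $\fb$ stays above $Y$ outside $[-R-1,R+1]$ with positive probability. On that interval the measure has full support. Hence $\Pb(E)=0$, and $X^N\Rightarrow\Tc_t\fg$.

\emph{Step 3: removing the viscosity.} Let $F$ be a test functional that depends on finitely many points and vanishes when its argument is below some fixed level at $0$. Put
\[
I_N(\nu)=\int\psi(h)\,\E_hF(\hh_t^N)\,m(\mathrm dh),\qquad
I=\int_{\fg(0)\ge0}\vp(\fg)\,\E F(\Tc_t\fg)\,\fm_a(\mathrm d\fg).
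\]
We claim that $I_N(0)\to I$. In case (B) this is Step 2. In case (A), Step 2 gives $I_N(\nu)\to I$ for every real $\nu\ge\nu_0$.

In the finite chain, the analogue of $I_N$ is the entire function
\[
I_{N,n}(\nu)=\bigl\langle\psi,\exp\bigl(Nt(L^{(n)}+\nu S^{(n)})\bigr)F\bigr\rangle_{L^2(m_n)}\qquad(\nu\in\mathbb C),
\]
where $F$ is read as a function of $h$ through the rescaling at time $t$. The symmetric part of $L^{(n)}$ is $\kappa/2$ plus the reversible generator $(L^{(n)}+L^{*(n)})/2$. For fixed neighbors, this generator moves $h_i$ irreducibly on its finite range, and only finitely many such one-height chains occur. So its Dirichlet form is at least $c_0$ times that of $S^{(n)}$, for some $c_0>0$ that depends only on the model. For $\operatorname{Re}\nu>-c_0$ the exponential therefore has norm at most $e^{\kappa Nt/2}$. Moreover
\[
\|\psi\|_2^2\le C\delta,\qquad e^{\kappa Nt}\|F\|_2^2\le C\Lambda_N/\delta .
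\]
Thus $|I_{N,n}|\le C$ on this half-plane, uniformly in $N$ and $n$. Vitali's theorem, as $n\to\infty$, extends $I_N$ analytically to the half-plane with the same bound. Applied again as $N\to\infty$, it shows that $I_N\to I$ on the whole half-plane, and in particular at $\nu=0$.

From now on $\nu=0$. The functionals $\vp$ and $F$ determine joint laws, and Lemma \ref{l:step} gives tightness. So \eqref{eq:conv} holds for the shifted $a$-step. Subtracting $\hh_0^N(0)$ gives it for the $a$-step, and Lemma \ref{l:reduce} gives it for all admissible data.

\emph{Step 4: joint convergence.} By Skorokhod's representation we may take the initial data to be deterministic. Deterministic admissible data lie, with probability close to one, between vertical translates of an $a$-step and a $(-a)$-step. So by Lemma \ref{l:step} their evolutions have tight norms.

Let the clocks run on all of $\R$, and fix a countable dense set of times containing all $s_k$ and $t_k$. For $\fn\in\mathrm{NW}$ put $\fn_l(x)=\max_y\{\fn(y)-l|x-y|\}$, which decreases to $\fn$ as $l\to\infty$. Let $\Kc^N_{s,t}\fn_l$ be the rescaled evolution from time $Ns$ to time $Nt$ of the profile $\fn_l$, rounded to integer heights. Given any subsequence, pass to a further one along which these countably many functions, the $\hh^{N,k}_{t_k}$, and all their norms converge jointly. We may assume that the convergence is almost sure. Call the limits $\Kc_{s,t}\fn_l$ and $\hh^k$. Define $\Kc_{s,t}\fn$ as the decreasing limit in $l$, and let $\Kc_{s,s}$ be the identity.

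By \eqref{eq:conv}, $\Kc_{s,t}\fn$ has the law of $\Tc_{s,t}\fn$. Independence and commutation with constants are inherited from the clocks. Suppose $\fn'\le\Kc_{s,r}\fn$, and fix $l$ and $\ve>0$. Local uniform convergence and boundedness of the norms give $\fn'_{l'}-\ve\le\Kc^N_{s,r}\fn_l$ on $\R$, for some $l'$ and all large $N$. By (C1), $\Kc_{r,t}\fn'-\ve\le\Kc_{s,t}\fn_l$. Thus Theorem \ref{k:dz} applies and provides a directed landscape. The same comparison shows that $\hh^k\ge\Tc_{s_k,t_k}\fn$ for all $\fn\le\fg_k$, and so $\hh^k\ge\Tc_{s_k,t_k}\fg_k$. The two sides have the same law by \eqref{eq:conv}, so they are equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:fan}]
For each $a>0$ and large $N$, the step lies below the $a$-step in a suitable coupling. As $a\to\infty$, $\Tc_t\fB_a$ decreases to $\Lc(0,0;\cdot,t)$. So Theorem \ref{t:main} gives
\[
\limsup_N\E F(\hh_t^N)\le\E F(\Lc(0,0;\cdot,t))
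\]
for increasing test functionals $F$. It remains to prove the reverse inequality.

\emph{A one-point bound.} Fix $s>0$ and $x$, and define $z$ by $G'(z)Ns=\lfloor vNs\rfloor+\ell x$. Then $z-u$ is of order at most $N^{-1/3}$, and $\sigma^{z,z}$ is admissible. Couple this stationary process above ours. By Proposition \ref{p:mean}(b), the rescaled gap at $(s,x)$ has mean at most $Cs^{1/3}$. By Theorem \ref{t:main}, the stationary height converges to a variable that is at least $\Lc(0,0;x,s)$. Markov's inequality gives
\begin{equation}\label{eq:onept}
\limsup_N\Pb\{\hh_s^N(x)<-x^2/s-Ms^{1/3}\}\le\eta(M),
\end{equation}
where $\eta$ does not depend on $s$ or $x$, and $\eta(M)\to0$ as $M\to\infty$. The same bound holds at the lattice point nearest to $x$.

\emph{A barrier.} We may now start from the shifted step, since the shift is of order one. Fix $\ve>0$. By \eqref{eq:onept}, choose $s<\min(\ve,t)$ such that $\hh_s^N(0)\ge-\ve/2$ with probability at least $1-\ve$ for large $N$. The values of $\hh_s^N$ at the lattice points nearest to the integers are tight. Given these values, $\hh_s^N$ stochastically dominates their interpolation by independent bridges, by the FKG inequality and Proposition \ref{p:rev}. This interpolation is tight in $C(\R)$, and the infimum of a compact subset of $C(\R)$ is continuous. So there is a smooth deterministic $\fb$ with
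\[
\fb(0)=-\ve,\qquad\fb(x)\le-2x^2/s,\qquad\Pb\{\hh_s^N\ge\fb\}\ge1-2\ve\quad\text{for large }N .
\]
By \eqref{eq:parab}, $\Tc_{s,t}\fb(x)\le-x^2/(t-s/2)+o(x^2)$ as $|x|\to\infty$. Together with \eqref{eq:onept}, this lets us choose $R$ so large that $F$ depends only on $[-R+1,R-1]$ and each of the events
\begin{equation}\label{eq:ends}
\Tc_{s,t}\fb(\pm R)<-\frac{R^2}{t-s/4},\qquad\hh_t^N(\pm R)>-\frac{R^2}{t-s/4}
\end{equation}
has probability at least $1-\ve$, for large $N$. Here $\pm R$ are rounded to lattice points.

By Lemma \ref{l:step} and the comparison with an $a$-step, choose $A$ such that $\hh_s^N(x)\le A(1+|x|)-1$ for all $x$ with probability at least $1-\ve$. For $R'>1$ let $\fb^-$ equal $\fb$ on $[-R',R']$ and be constant on each side of it. Let $\fb^+$ be a Lipschitz function between $\fb^-$ and $A(1+|x|)$, equal to $\fb$ for $|x|\le R'-1$ and to $A(1+|x|)$ for $|x|\ge R'$. For $R'$ large, the first event in \eqref{eq:ends} holds for $\fb^+$ with probability at least $1-2\ve$. Let $b^\pm$ be the height functions obtained by rounding $\fb^\pm$ down, and run them from time $Ns$ with the same clocks. Theorem \ref{t:main} applies to both.

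\emph{Comparison.} On the events above, let $[i_-,i_+]$ be the maximal interval that contains the sites corresponding to $[-R',R']$ and on which $h(Ns)\ge b^-$. It may be infinite. Define $b=b^-$ on $[i_--1,i_++1]$ and $b=\max(b^-,h(Ns))$ elsewhere. This is a height function, and $b^-\le b\le b^+$. The difference $h(Ns)-b$ is non-negative on $[i_-,i_+]$ and non-positive outside, so (C3) applies.

At time $Nt$, except with probability $C\ve$, we have $h>b^+\ge b$ at the two sites corresponding to $\pm R$. By (C3), $h\ge b\ge b^-$ between them. The rescaled $b^-$ converges in law to $\Tc_{s,t}\fb^-\ge\Lc(0,s;\cdot,t)-\ve$. Therefore
\[
\liminf_N\E F(\hh_t^N)\ge\E F\bigl(\Lc(0,s;\cdot,t)-\ve\bigr)-C\ve\|F\|_\infty .
\]
Letting $\ve\to0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:scp}]
By the sandwich, the spatial increments of $\hh_1^N$ have bounded moments of all orders on compact sets. So their moments converge along with their laws.

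Let $\alpha\ne\beta$. Summing the first identity in \eqref{eq:scp} and using Theorem \ref{t:main}, we get
\[
\int_0^x\hat\Pb^{\vr,\la}\Bigl\{\frac{Q(N)-vN}\ell\le y\Bigr\}\di y\longrightarrow\frac{\alpha x-M(x)}{\alpha-\beta}.
\]
The left sides are convex in $x$, so their derivatives converge wherever the limit is differentiable. By Proposition \ref{p:mean}(a), $M-\E\fg$ is bounded. So $M'$ tends to $\alpha$ at $-\infty$ and to $\beta$ at $+\infty$, and the limit is a probability distribution.

Let $\alpha=\beta=0$, and take smooth compactly supported $\vp,\psi$. The second identity in \eqref{eq:scp} gives
\[
\E\Bigl[\int\vp\di\hh_1^N\int\psi\di\hh_0^N\Bigr]=2\,\hat\E\int\vp(x)\,\psi\Bigl(x-\frac{Q(N)-vN}\ell\Bigr)\di x+o(1).
\]
We compute the limit of the left side by Gaussian integration by parts, as in \cite{P}. Let $\fg=\sqrt2B$, and let $X_x$ be the maximizer in the definition of $\Tc_1\fg(x)$. It is a.s.\ unique because $B$ is independent of $\Lc$, and $X_x-x$ has the law of $X_0$. The derivative of $\Tc_1\fg(x)$ in the direction $\Psi(y)=\int_0^y\psi$ is $\Psi(X_x)$. So $\E[\Tc_1\fg(x)\int\psi\di\fg]=2\,\E\Psi(x+X_0)$, and the limit equals $2\,\E\int\vp(x)\psi(x+X_0)\di x$. Convolutions of this kind are dense among continuous functions vanishing at infinity. Hence $(Q(N)-vN)/\ell\Rightarrow-X_0$, which has the law of $X_0$ by reflection.
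\end{proof}

\end{document}
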